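\documentclass[11pt,letterpaper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\xc}{\mathrm{xc}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\title{The matching polytope has extension complexity at least $1.3^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rothvo{\ss} proved that every linear extended formulation of the perfect matching polytope
on $n$ nodes has size $2^{\Omega(n)}$. The smallest known formulations have size $2^{n/2}$,
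up to a polynomial factor. Which base is the right one?

We prove a lower bound of $2^{(\kappa-o(1))n/2}$, where $\kappa$ is the value of an
information-theoretic minimization problem about a single edge, and $1.3<2^{\kappa/2}<4/3$.
The bound survives small relative errors in the entries of the slack matrix, and in that
setting it is optimal: we construct approximate non-negative factorizations with
$2^{(\kappa+o(1))n/2}$ terms.
\end{abstract}

\section{Introduction}

A polytope with exponentially many facets can be the projection of a polyhedron with few
facets, and then it can be optimized over by a small linear program. The least number of
facets in such a lift of $P$ is the \emph{extension complexity} $\xc(P)$.
Yannakakis~\cite{Yan} identified it with the non-negative rank of the slack matrix. Fiorini,
Massar, Pokutta, Tiwary and de Wolf~\cite{FMPTW} used this to prove an exponential lower bound
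for the correlation polytope, and Kaibel and Weltge~\cite{KW} obtained the explicit bound
$1.5^n$ for it.

Our subject is the \emph{perfect matching polytope} $P_{PM}(n)$ of the complete graph on a
set $V$ of $n$ nodes, where $n$ is even. By Edmonds~\cite{Edm}, it is described by
non-negativity, the degree equations, and the inequalities $x(\delta(U))\ge1$ for all
$U\subseteq V$ of odd size. The slack of a perfect matching $M$ in such an inequality is
\[
 S(U,M)=k(U,M)-1,\qquad\text{where } k(U,M):=|\delta(U)\cap M| .
\]
Rothvo{\ss}~\cite{Rot} showed that $\xc(P_{PM}(n))=2^{\Omega(n)}$. Braun and
Pokutta~\cite{BP} extended this to close approximations of the polytope $P_M(n)$ of all
matchings, and Sinha~\cite{Sin} treated the whole range of approximation factors. A recent
preprint of OpenAI~\cite{OAI} proves a $2^{\Omega(n)}$ bound even for semidefinite lifts.

These theorems leave the constant in the exponent unspecified, and the constant that comes
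out of~\cite{Rot} is extremely small. On the other side, Faenza, Fiorini, Grappe and
Tiwary~\cite{FFGT} gave a formulation of $P_{PM}(n)$ of size $\mathrm{poly}(n)\,2^{n/2}$, and
Szusterman~\cite{Szu} gave one of size $\mathrm{poly}(n)\,1.5^n$ for $P_M(n)$. So the base of
the exponential for $P_{PM}(n)$ lies between a number barely above $1$ and $\sqrt2$.

\subsection{Our contribution}

Our exponent is defined as follows. Logarithms and entropies are in base $2$.

\begin{definition}
A \emph{scheme} consists of a finite set $\Sigma$ of colors, a symmetric matrix
$p\in\mathbb R_{\ge0}^{\Sigma\times\Sigma}$, and vectors $a_0,a_1\in\mathbb R_{\ge0}^\Sigma$ with
$a_0^Tpa_0=a_1^Tpa_1=1$. Its \emph{rate} is $a_0^Tpa_1$. Let $u$ be a uniform bit and draw
colors $X,Y$ with $\Pr[X=x,Y=y\mid u]=p_{xy}\,a_u(x)\,a_u(y)$. The \emph{cost} of the scheme is
\[
 I(X;Y\mid u)+I(X,Y;u).
\]
Let $\kappa(\lambda)$ be the infimum of the costs of all schemes of rate at most $\lambda$, and
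put $\kappa:=\kappa(1/2)$.
\end{definition}

\begin{theorem}\label{thm:main}
We have $\xc(P_{PM}(n))\ge2^{(\kappa-o(1))n/2}$, and $1.3<2^{\kappa/2}<4/3$. In particular,
$\xc(P_{PM}(n))\ge1.3^n$ for all large even $n$.
\end{theorem}

The constant $\kappa$ does not depend on our way of proving this. It is the exact exponent of
the \emph{approximate} non-negative rank of $S$ (see~\cite{KMSY} for this notion), in the limit
of small error.

\begin{theorem}\label{thm:robust}
The following hold for all sufficiently large even $n$, depending on the constants.
\begin{enumerate}
\item[(a)] For every $c<\kappa$ and $\theta\in(0,1]$ there is an $\eps>0$ such that each
non-negative matrix $S'$ with $|S'-(k-\theta)|\le\eps k$ entrywise has non-negative rank
larger than $2^{cn/2}$.
\item[(b)] For every $c>\kappa$ and $\eps>0$ there is a matrix $S'$ with $|S'-S|\le\eps S$
entrywise and non-negative rank at most $2^{cn/2}$.
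\end{enumerate}
\end{theorem}

Part (a) also gives the theorem of Braun and Pokutta with a base that does not depend on the
approximation parameter.

\begin{corollary}\label{cor:apx}
Fix $0\le\alpha<1$. Every polytope $P$ with
$P_M(n)\subseteq P\subseteq(1+\frac\alpha n)P_M(n)$ has $\xc(P)\ge2^{(\kappa-o(1))n/2}$.
\end{corollary}

We do not decide whether the upper bound $2^{n/2}$ is tight for exact formulations.
Theorem~\ref{thm:robust}(b) shows that it is \emph{not} tight for approximate factorizations.
Hence no argument that tolerates small relative errors in $S$, as the one in~\cite{Rot} does,
can improve the exponent in Theorem~\ref{thm:main}.

\section{Our approach}

Write $n=2N$, and let $h$ be the binary entropy function. Given $U$ and $M$, the edges of $M$
in $\delta(U)$ are \emph{cut}. An uncut edge has \emph{state} $1$ if it lies inside $U$, and
state $0$ otherwise. The \emph{non-negative rank} $\rk_+(S')$ is the least $r$ such that
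$S'(U,M)=\sum_{i=1}^rf_i(U)g_i(M)$ with $f_i,g_i\ge0$.

We use two known facts. First, $\xc(P_{PM}(n))\ge\rk_+(S)$ by~\cite{Yan}. Second, if a polytope
$P$ contains some points and satisfies some inequalities, then the matrix of their slacks has
non-negative rank at most $\xc(P)+1$ by~\cite{BFPS}. In Corollary~\ref{cor:apx}, the edges
inside an odd set $U$ have total value at most $(|U|-1+\alpha)/2$ on $P$, and a perfect matching
has slack $(k-1+\alpha)/2$ in this inequality. So both lower bounds follow from
Theorem~\ref{thm:robust}(a). The numerical bounds on $\kappa$ are proved in
Section~\ref{sec:kappa}.

Let us explain where schemes come from. For a coloring $x:V\to\Sigma$ put
$f_x(U)=\prod_{v}a_{\one[v\in U]}(x_v)$ and $g_x(M)=\prod_{vw\in M}p_{x_vx_w}$. If the scheme has
rate $\lambda$, then
\begin{equation}\label{eq:coloring}
 \sum_xf_x(U)g_x(M)=\lambda^{k(U,M)} .
\end{equation}
This sum can be compressed to about $2^{\cost\cdot N}$ terms. Naming $j$ cut edges takes only
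$n^{2j}$ terms, so a scheme supplies all the matrices $\binom kj\lambda^k$ with constant $j$. For
$\lambda=1/2$ these generate the slack, since
$k-1=\sum_j\big(2j-1+(-1)^j\big)\binom kj2^{-k}$ for $k\ge1$. For $\lambda>1/2$ they do not, as
Lemma~\ref{lem:weights} shows.

\begin{lemma}\label{lem:cont}
We have $\kappa(\lambda)\le1$ for all $\lambda\ge0$, and $\kappa(\cdot)$ is continuous at $1/2$.
\end{lemma}
\begin{proof}
Take a scheme and multiply $p$ by $1-\beta$. Add colors $*_0,*_1$ with
$a_u(*_v)=\one[u=v]$ and $p_{*_u*_u}=\beta$, all other new entries of $p$ being $0$. The rate is
multiplied by $1-\beta$, and the new cost is $(1-\beta)\cost+h(\beta)+\beta$. Taking $\beta=1$
gives the first claim. The second follows since $\kappa(\cdot)$ is non-increasing.
\end{proof}

\begin{lemma}\label{lem:weights}
Let $\frac12<\lambda<1$ and $\theta>0$. There are an odd $k_0$ and reals $w_1,w_3,\dots,w_{k_0}$
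with $\sum_kw_k(k-\theta)\le-2$ such that $\sum_kw_k\varphi_k\ge\sum_k\varphi_k$ for all sequences
\begin{equation}\label{eq:cone}
 \varphi_k=\sum_{j\ge0}\psi_j\binom kj\lambda^{k-j}\qquad(\psi_j\ge0).
\end{equation}
Here the sums over $k$ run over the odd $k\le k_0$.
\end{lemma}
\begin{proof}
For each $k_0$, the sequences \eqref{eq:cone} form a finitely generated cone. It suffices to
show that $(k-\theta)_k$ lies outside this cone for some $k_0$. Then we can scale up a
separating vector and add $1$ to each of its entries.

Suppose otherwise. Each coefficient $\psi_j$ stays bounded as $k_0\to\infty$, so a limit gives
$\psi_j\ge0$ with $\varphi_k=k-\theta$ for all odd $k$. Define $\varphi_k$ by \eqref{eq:cone} for even
$k$ as well. Since $\lambda\varphi_k\le\varphi_{k+1}$, we have $\varphi_k=O(k)$. For real $z>1$ it
follows that $\sum_k\varphi_kz^{-k-1}=\sum_j\psi_j(z-\lambda)^{-j-1}<\infty$. The second series
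therefore converges outside the disc $\Delta=\{|z-\lambda|\le1-\lambda\}$. Thus
\[
 G(z)=\sum_{k\ge0}\big(\varphi_k-(k-\theta)\big)z^{-k-1}
     =\sum_{j\ge0}\frac{\psi_j}{(z-\lambda)^{j+1}}-\frac1{(z-1)^2}+\frac\theta{z-1}
\]
extends analytically to the complement of $\Delta$. Only even $k$ contribute, so $G$ is odd. As
$\lambda>1/2$, the discs $\Delta$ and $-\Delta$ are disjoint, and $-G(-z)$ continues $G$ to an
entire function. It vanishes at infinity, so it is zero. But its first coefficient is
$\psi_0+\theta>0$.
\end{proof}

Now fix $0<c<c'<c''<\kappa$ and $\theta$. By Lemma~\ref{lem:cont} we can choose
$\frac12<\lambda_0<\lambda_1<\lambda_2<1$ with $\kappa(\lambda_2)>c''$. Take $k_0$ and $w$ from
Lemma~\ref{lem:weights} for $\lambda_0$. Until the end of Section~\ref{sec:split}, sums over $k$
run over the odd $k\le k_0$. Choose $\eps\le1$ with $\eps\sum_k|w_k|k\le1$, and assume that
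Theorem~\ref{thm:robust}(a) fails for infinitely many $n$.

The weights $w$ play the role of the separating hyperplane in~\cite{Rot}. As in the work of
Razborov~\cite{Raz} and Rothvo{\ss}, we examine the factorization on a gadget of constant size.
Those proofs make it nearly uniform there, which forces $c$ to be tiny. We allow it to carry
almost $\kappa$ bits per edge, and determine its structure instead.

Let $K$ be a large constant and $W=\{1,\dots,4K\}$. A \emph{rectangle} is a pair $(f,g)$ of
non-negative functions, on the odd subsets and on the perfect matchings of $W$ respectively.
For a pair $e\subseteq W$, let $f^{e,0}$ and $f^{e,1}$ be the vectors with entries $f(U)$ and
$f(U\cup e)$, indexed by the odd $U\subseteq W\setminus e$.

\begin{definition}
A rectangle is \emph{split} if $f^{e,0}$ and $f^{e,1}$ are linearly dependent for every edge $e$
of every matching in $\supp(g)$.
\end{definition}

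A \emph{configuration} is a triple $(U,M,B)$ on $W$, where $B\subseteq M$ consists of $K$ uncut
edges. We write $D=M\setminus B$, and $\E_k$ for the average over all configurations with $k$ cut
edges. A configuration is \emph{balanced} if $\big||U\cap V(B)|-K\big|\le K^{2/3}$. If
$f(U)g(M)>0$, its \emph{information} is $\iota=\iota_1+\iota_2$, where
\[
 \iota_1=\log\frac{f(U)}{\E_{U'}f(U')},\qquad \iota_2=\log\frac{g(M)}{\E_{B'}g(B'\cup D)} .
\]
Here $U'$ is obtained from $U$ by giving the edges of $B$ uniformly random states, and $B'$ is a
uniform perfect matching of $V(B)$ among those with no edge cut by $U$. Let $\chi$ be $1$ on
$(-\infty,c']$, zero on $[c'',\infty)$, and linear in between. Put
\[
 \Phi_k(f,g)=\E_k\big[f(U)\,g(M)\,\chi(\iota/K)\big].
\]
The lower bound rests on two lemmas, proved in the next two sections.

\begin{lemma}\label{lem:extract}
There is a $c_1>0$ such that for every large $K$ there is a finite measure $\mm$ on split
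rectangles with $\int f(U)g(M)\,d\mm\le2k(U,M)$ for all $U,M$, and
\[
 \sum_kw_k\int\Phi_k\,d\mm\le0,\qquad\sum_k\int\Phi_k\,d\mm\ge c_1 .
\]
\end{lemma}

\begin{lemma}\label{lem:positive}
As $K\to\infty$, uniformly over all split rectangles,
\[
 \sum_kw_k\Phi_k\ge\frac12\sum_k\Phi_k-o(1)\sum_k\E_k[fg]
 -O(1)\sum_k\E_k\big[fg\,\one_{\mathrm{unbalanced}}\big].
\]
\end{lemma}

Integrate the second lemma against the measure from the first. Under $\E_k$ the states in $B$
are uniform and independent, so only an $o(1)$ fraction of the configurations is unbalanced. We
get $0\ge c_1/2-o(1)$, which is false for large $K$. This proves Theorem~\ref{thm:robust}(a).

\section{From the factorization to a gadget}

In this section we prove Lemma~\ref{lem:extract}. We have $S'=\sum_{i=1}^rf_ig_i$ with
$r\le2^{cN}$ and $S'\le2k$. The constant $K$ is fixed and $n\to\infty$. Constants in $O(\cdot)$ do
not depend on $K$ unless we say so.

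\subsection{Discarding cuts}

Let $\mu_k$ be the uniform distribution on tuples $(U,M,e_1,\dots,e_{N-k})$, where $k(U,M)=k$ and
the $e_j$ list the uncut edges. Let $\mu$ be the average of the $\mu_k$. Put
$V_t=V\setminus(e_1\cup\dots\cup e_t)$ and $U_t=U\cap V_t$. Under every $\mu_k$, the edges
$e_1,\dots,e_t$ are uniformly random disjoint pairs with uniform independent states. Given them,
the rest of the tuple has the distribution $\mu_k$ on $V_t$.

A \emph{point} is a tuple together with an index $i$. Let $\nu_k$ be the measure on points with
density $f_i(U)g_i(M)$ with respect to $\mu_k$, and let $\nu=\sum_k\nu_k$. We write $\nu[\xi]$ for
the integral of $\xi$. Then $\nu[1]=O(1)$, and $\sum_kw_k\nu_k[1]\le-1$ by the choice of $\eps$.

For $s\le N-K$ and odd $U'\subseteq V_s$ define
\[
 \ell_s(U')=\sum_kw_k\,\E_{\mu_k}\big[g_i(M)\one[U_s=U']\;\big|\;e_1,\dots,e_s\big].
\]
Let $A_t$ be the indicator that $\ell_s(U_s)\le0$ for all $s\le t$, with $A_{-1}=1$. We think of a
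point as being discarded once $A_t=0$. Note that $A_t$ is a function of $(i,U,e_1,\dots,e_t)$,
defined for every odd $U$ that cuts none of $e_1,\dots,e_t$. For any function $\xi$ of
$(i,U,e_1,\dots,e_s)$ we have
\[
 \sum_kw_k\nu_k[\xi]=\sum_i\E_{e_1,\dots,e_s}\Big[2^{-s}\sum_Uf_i(U)\,\xi\,\ell_s(U_s)\Big],
\]
where $U$ ranges over the odd sets that cut none of $e_1,\dots,e_s$. Consequently
\begin{equation}\label{eq:negative}
 \sum_kw_k\nu_k[A_s\xi]\le0\qquad\text{for every such function }\xi\ge0 .
\end{equation}
Likewise $\sum_kw_k\nu_k[A_{s-1}-A_s]\ge0$. Hence $\sum_kw_k\nu_k[A_t]\le-1$ for all $t$, and
$\nu[A_t]\ge2c_0$ with $c_0=1/(2\|w\|_\infty)$.

For odd $U'\subseteq V_t$, let $f_{i,t}(U')$ be the average of $f_i(U)A_t$ over the $2^t$ sets $U$
with $U_t=U'$ that cut none of $e_1,\dots,e_t$. For odd $U'\subseteq V_{t+1}$ we then have
\begin{equation}\label{eq:average}
 f_{i,t+1}(U')\le\tfrac12\big(f_{i,t}(U')+f_{i,t}(U'\cup e_{t+1})\big).
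\end{equation}

\subsection{The information budget}

We reveal the matching on a prefix of the edges and the cut on the remaining ones. This is
the conditioning used in the direct sum theorem for internal information~\cite{BBCR}. We need
it point by point, since the discarded points could otherwise carry away all the low
information.

Let $T$ be the largest multiple of $K$ with $T\le N-K$. The \emph{block times} are
$t=0,K,\dots,T-K$, and $B_t=\{e_{t+1},\dots,e_{t+K}\}$. Put $F_t=f_{i,t}(U_t)$, and let $\bar F_t$
be the average of $f_{i,t}$ over the $2^K$ ways of resetting the states in $B_t$. Put
\[
 G_t=\E_\mu[g_i(M)\mid U,e_1,\dots,e_t],\qquad
 \bar G_t=\E_\mu[g_i(M)\mid U,e_1,\dots,e_t,V(B_t)] .
\]
On points of positive weight with $A_t=1$ define
$\jmath_t=\log(F_t/\bar F_t)+\log(G_{t+K}/\bar G_t)$. This is a function of
$(i,U,e_1,\dots,e_{t+K})$.

\begin{lemma}\label{lem:budget}
There is a $c_1>0$ such that, for large $K$ and then large $n$, a constant fraction of the block
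times satisfies $\nu[A_t\chi(\jmath_t/K)]\ge2c_1$.
\end{lemma}
\begin{proof}
Let $m_i=\E_\mu[f_ig_i]$, $\alpha_i=\E_\mu f_i$ and $\beta_i=\E_\mu g_i$, ignoring indices with
$m_i=0$. Then $\sum_i\alpha_i\beta_i\le\max S'\le n$. Observe that $F_t$ is the conditional
$\mu$-expectation of $f_i(U)A_t$ given $M$, the ordering and $U_t$. So a factor $1/F_t$ cancels
$f_iA_t$ in an integral, and similarly $1/G_t$ and $1/\bar G_t$ cancel $g_i$. Therefore the four
functions
\[
 \frac{m_i}{\beta_iF_T},\qquad\frac{m_i}{\alpha_iG_0},\qquad\frac{\alpha_i\beta_i}{m_i},\qquad\frac1{m_i}
\]
have $\nu$-integrals $O(1)$, $O(1)$, $O(n)$ and $O(r)$ over $\{A_T=1\}$. Their product is
$1/(F_TG_0)$. Moreover $F_0G_T\le2k_0$, because $f_ig_i\le S'$. By Markov's inequality there is a
set $\Omega\subseteq\{A_T=1\}$ with $\nu(\Omega)\ge c_0$ on which
\[
 \log\frac{F_0G_T}{F_TG_0}\le cN+O(\log n).
\]
By \eqref{eq:average} we have $\bar F_t\ge F_{t+K}$. Telescoping, and bounding the negative parts
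of the $\jmath_t$ by means of $\log x\le x$, we find on $\Omega$
\[
 \sum_t\max\{\jmath_t,0\}\le cN+O(\log n)+\sum_t
 \Big(\frac{G_t}{\bar G_t}+\frac{\bar F_t}{F_t}+\frac{\bar G_t}{G_{t+K}}\Big).
\]
By the same cancellation, each of the three ratios has integral at most $\nu[1]$ over
$\{A_t=1\}$. There are $N/K-O(1)$ block times. So the average over $t$ of
$\nu(\Omega\cap\{\jmath_t\le c'K\})$ is at least $(1-c/c')c_0-O(1/K)-o(1)$. The claim follows with
$c_1=(1-c/c')c_0/4$.
\end{proof}

\subsection{Choosing the gadget}

Let $D$ consist of the cut edges and the last $K-k$ edges of the ordering. Fix a block time $t$,
and identify $V(B_t\cup D)$ with $W$ by a uniformly random bijection. The index $i$ and the data
$(e_1,\dots,e_t,W,U_t\setminus W)$ determine a rectangle on $W$:
\[
 f(U')=f_{i,t}\big(U'\cup(U_t\setminus W)\big),\qquad
 g(M')=\E_{M''}\,g_i\big(M'\cup M''\cup\{e_1,\dots,e_t\}\big).
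\]
Here $M''$ is a uniform perfect matching of $V_t\setminus W$ among those with no cut edge. The
data have the same distribution under every $\mu_k$. Let $\mm_t$ be the resulting distribution of
$(f,g)$, summed over $i$.

Given the data, $(U\cap W,B_t\cup D,B_t)$ is a uniform configuration with $k$ cut edges. The
states of $e_1,\dots,e_t$ and the matching on $V_t\setminus W$ are uniform and independent of it
and of each other. Hence
\[
 \int\Phi_k\,d\mm_t=\nu_k[A_t\chi(\iota/K)].
\]
Also $\int f(U)g(M)\,d\mm_t\le2k(U,M)$ for all $U,M$, since the left side is at most an average of
entries of $S'$ with $k(U,M)$ cut edges. We now show that three error terms are $o(1)$ on average
over the block times.

\emph{Discarded points.} The numbers $\nu[A_t-A_{t+K}]$ sum to $O(1)$. By \eqref{eq:negative} with
$s=t+K$, we have $\sum_kw_k\nu_k[A_t\chi(\jmath_t/K)]\le\|w\|_\infty\,\nu[A_t-A_{t+K}]$.

\emph{The difference between $\iota$ and $\jmath_t$.} We have $\iota_1=\log(F_t/\bar F_t)$. Normalize
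$\nu$ to a probability measure. Then $G_{t+K}/\bar G_t$ is the density of $B_t$ given
$(i,U,e_1,\dots,e_t,V(B_t))$, relative to the uniform distribution on the uncut matchings of
$V(B_t)$. If we also condition on $D$, the density becomes $2^{\iota_2}$. So the mean of
$\iota_2-\log(G_{t+K}/\bar G_t)$ is
\[
 I\big(B_t;D\mid i,U,e_1,\dots,e_t,V(B_t)\big)\le I\big(e_{t+1},\dots,e_{t+K};D\mid i,U,e_1,\dots,e_t\big).
\]
These numbers sum to at most $H(D)=O(K\log n)$. By Pinsker's inequality, a log-likelihood ratio
with mean $d$ has mean absolute value at most $d+O(\sqrt d)$. Thus $\nu[A_t|\iota-\jmath_t|]$ is
$o(1)$ on average.

\emph{The distance from being split.} With the Euclidean norm, put
\[
 \Delta(f,g)=\sum_e\Big(\sum_{M\ni e}g(M)\Big)
 \Big(\|f^{e,0}\|+\|f^{e,1}\|-\|f^{e,0}+f^{e,1}\|\Big).
\]
This is non-negative, and it vanishes only on split rectangles. Consider a new experiment. Pick
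a uniform set $W'$ of $4K-2$ nodes, a uniform ordered perfect matching $e_1,\dots,e_{N-2K+1}$ of
the other nodes, and uniform states for these edges. Let $\gamma_i$ be the sum of $g_i$ over all
completions of this matching on $W'$. Let $U^{>t}$ be the union of the edges $e_j$ with $j>t$
that have state $1$, and put
\[
 \Pi_t=\sum_i\E\Big[\gamma_i\,\big\|\big(f_{i,t}(U'\cup U^{>t})\big)_{U'\subseteq W'\text{ odd}}\big\|\Big].
\]
As $S'\le2k$, the number $\Pi_0$ is bounded in terms of $K$. Taking $W=W'\cup e_{t+1}$ reproduces
the distribution of the data, with $e_{t+1}$ a uniform pair in $W$. So \eqref{eq:average} gives
\[
 \Pi_t-\Pi_{t+1}\ge\tfrac12\tbinom{4K}2^{-1}\int\Delta\,d\mm_t
\]
at block times, and $\Pi_t\ge\Pi_{t+1}\ge0$ at all times. Hence $\int\Delta\,d\mm_t$ is $o(1)$ on
average.

For each $n$, choose a block time that satisfies Lemma~\ref{lem:budget} and makes all three
errors $o(1)$. Since $\chi$ is Lipschitz, we get $\sum_kw_k\int\Phi_k\,d\mm_t\le o(1)$ and
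$\sum_k\int\Phi_k\,d\mm_t\ge2c_1-o(1)$. The functions $f(U)g(M)$, $\Phi_k$ and $\Delta$ are
continuous, and homogeneous of degree one in each of $f$ and $g$. So we may rescale to
$\|f\|_1=\|g\|_1=1$ and move the factor into the measure. This gives measures of bounded total
mass on a compact space. Any weak limit of a subsequence proves Lemma~\ref{lem:extract}.

\section{Split rectangles}\label{sec:split}

We turn to Lemma~\ref{lem:positive}. Fix a split rectangle with $f\ne0$ and $g\ne0$. In this
section $K\to\infty$, and all estimates are uniform in the rectangle.

\subsection{The concept of classes}

Let $E$ be the set of edges that occur in matchings of $\supp(g)$. Let $\Gamma$ be the graph of
all $e\in E$ for which $f^{e,0}$ and $f^{e,1}$ are both non-zero. For $e\in\Gamma$ we have
$f^{e,1}=t_ef^{e,0}$ with $t_e>0$. So \emph{flipping} the state of an uncut edge of $\Gamma$
multiplies $f$ by $t_e^{\pm1}$, whatever the rest of $U$ is.

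A \emph{class} is a component of $\Gamma$ with at least one edge. It is \emph{odd} if it is not
bipartite. In a bipartite class with sides $Q',Q''$, call the nodes of
$(Q'\cap U)\cup(Q''\setminus U)$ \emph{tokens} and the others \emph{holes}. A class is
\emph{mobile} for $U$ if it is odd, or if it has at least two tokens and two holes. An uncut edge
of $\Gamma$ in a bipartite class joins a token to a hole. So an immobile class contains at most
one such edge of any given matching.

\begin{lemma}\label{lem:classes}
\begin{enumerate}
\item[(a)] For an odd class $Q$ there are numbers $r_v>0$ and a function $f_Q$ with
$f(U)=f_Q(U\setminus Q)\prod_{v\in U\cap Q}r_v$ for all odd $U$. If $vw\in E$ with $v\in Q$ and
$w\notin Q$, then $w$ lies in all sets of $\supp(f)$ or in none.
\item[(b)] Let $f(U)>0$, and let $e\in E$ be uncut with both ends in mobile classes. Then
$e\in\Gamma$.
\end{enumerate}
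\end{lemma}
\begin{proof}
In a bipartite graph, a flip moves a token to an adjacent hole. If the graph is connected, such
moves connect all placements of the same number of tokens.

For (a), take a spanning tree of $Q$ and an edge that closes an odd cycle. The equations
$r_vr_w=t_{vw}$ on these edges have a positive solution. Then $f(U)/\prod_{v\in U\cap Q}r_v$ is
invariant under flips of these edges. Define tokens with respect to the tree. A flip of the
extra edge creates or destroys two tokens, so flips connect all subsets of $Q$ of the same
parity. This gives the formula. If $vw\in E$ leaves $Q$, then $f^{vw,b}=0$ for some $b$. We can
prescribe $v$ freely and correct the parity elsewhere in $Q$. So $f$ vanishes whenever
$\one[w\in U]=b$.

For (b), flips in a mobile class can give any two of its nodes prescribed values. Hence
$\supp(f)$ contains a set in which $e$ is uncut and has the opposite state.
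\end{proof}

For an edge $e=vw\in E$ with $v$ in an odd class $Q$, define
\[
 \lambda_e=\begin{cases}(r_v+r_w)/(1+r_vr_w)&\text{if }w\in Q,\\
 r_v&\text{if $w\notin Q$ lies in no set of }\supp(f),\\
 1/r_v&\text{if $w\notin Q$ lies in all sets of }\supp(f).\end{cases}
\]
This is the total $f$-weight of the two ways to cut $e$, divided by that of the two ways not to
cut it. For a set $C\subseteq E$ put
\[
 \Lambda_Q(C)=\frac1K\sum_{e\in C:\ e\cap Q\ne\emptyset}\min\{\lambda_e,\sqrt K\}.
\]
A configuration with $f(U)g(M)>0$ is \emph{good} if $\Lambda_Q(D)\ge\lambda_0$ for some odd class
$Q$, and \emph{bad} otherwise.

\subsection{Contribution of good configurations}

Fix $M\in\supp(g)$, the set $B$, and the states in $B$, and suppose that
$\Lambda_Q(D)\ge\lambda_0$. Since the rectangle is split, $\iota$ takes the same value on all
remaining choices of $U$ with $f(U)>0$. Let $\varphi_k$ be the average of $f(U)$ over the remaining
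choices with $k$ cut edges. We claim that, for large $K$,
\begin{equation}\label{eq:good}
 \sum_kw_k\varphi_k\ge\frac12\sum_k\varphi_k .
\end{equation}

For an odd set $J\subseteq D$, let $F(J)$ be the average of $f$ over the $2^K$ choices whose cut
edges are exactly $J$. Let $D_Q$ be the set of edges of $D$ that meet $Q$. By
Lemma~\ref{lem:classes}(a), we have $F(J)=F'(J\setminus D_Q)\prod_{e\in J\cap D_Q}\lambda_e$ for some
$F'\ge0$. Choose numbers $0\le\lambda'_e\le\min\{\lambda_e,\sqrt K\}$ on $D_Q$ with sum
$\lambda_0K$, and set $\lambda'_e=0$ on the rest of $D$. Expanding
$\lambda_e=\lambda_e'+(\lambda_e-\lambda'_e)$ gives
\[
 F(J)=\sum_{J'\subseteq J}F''(J')\prod_{e\in J\setminus J'}\lambda'_e
\]
for some $F''\ge0$. If $|J'|=j\le k$, then the sum of $\prod\lambda'_e$ over the $(k-j)$-subsets of
$D\setminus J'$ is $(1+O(K^{-1/2}))(\lambda_0K)^{k-j}/(k-j)!$. Dividing by $\binom Kk$, we obtain
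\[
 \varphi_k=\big(1+O(K^{-1/2})\big)\sum_j\psi_j\binom kj\lambda_0^{k-j},\qquad
 \psi_j=j!\,K^{-j}\sum_{|J'|=j}F''(J') .
\]
Now \eqref{eq:good} follows from Lemma~\ref{lem:weights}.

\subsection{One class is enough}

We will read off a scheme from a bad configuration. A scheme has in effect a single odd class,
so we first show that further classes cannot lower the cost. Write
$h(a,b)=(a+b)\,h\big(\frac a{a+b}\big)$. This function is concave, homogeneous and superadditive.
Merging two atoms of masses $a$ and $b$ lowers an entropy by $h(a,b)$.

Consider a finite set of colors. One of them is called $*$, and the others are partitioned into
classes. A class is either \emph{bipartite}, and divided into two sides, or \emph{odd}, and its
colors $x$ carry numbers $r_x>0$. A distribution $P$ of $(u,X,Y)$ is \emph{admissible} if it is
symmetric in $X,Y$, the bit $u$ is uniform, and the following holds. If $X,Y\ne*$, they lie in the
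same class, on opposite sides if it is bipartite; and $P(1,x,y)=r_xr_yP(0,x,y)$ for $x,y$ in an
odd class. Define
\[
 \cost(P)=1+I(X;Y\mid u)-\sum_{x,y\ne*}h\big(P(0,x,y),P(1,x,y)\big).
\]
The \emph{rate} of an odd class $Q$ is $\E\big[\one[X\in Q]\;r_X^{1-2u}\,(1+\one[Y=*])\big]$.

\begin{lemma}\label{lem:oneclass}
If $P$ is admissible and all its odd classes have rate at most $\lambda$, then
$\cost(P)\ge\kappa(\lambda)$.
\end{lemma}
\begin{proof}
First suppose that there is just one class, and that it is odd. Replace $*$ by $*_u$. Put
$a_0(x)=1$, $a_1(x)=r_x$ and $a_u(*_v)=\one[u=v]$. Put $p_{xy}=2P(0,x,y)$,
$p_{x*_u}=2P(u,x,*)/a_u(x)$, $p_{*_u*_u}=2P(u,*,*)$ and $p_{*_0*_1}=0$. This scheme has the same cost
and the same rate as $P$.

In general, let $\mathcal F$ be the event $X,Y\ne*$. Suppose that no odd class accounts for more
than half of $\Pr[\mathcal F]$. Let $L_X$ be the class of $X$, together with its side if the class
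is bipartite, and let $L_X=*$ if $X=*$. On $\mathcal F$, the labels $L_X,L_Y$ determine each other,
and no label has probability above $1/2$. So $H(L_X\mid\mathcal F)\ge1$. Let $\sigma_X$ indicate
$X\ne*$. For each fixed $u$, expand $H(L_X,L_Y)$ according to $(\sigma_X,\sigma_Y)$ and use
$H(L_X)\ge H(\sigma_X)+H(L_X\mid\sigma_X,\sigma_Y)$. This gives
$I(L_X;L_Y)\ge I(\sigma_X;\sigma_Y)+\Pr[\mathcal F]H(L_X\mid\mathcal F)$. Averaging over $u$,
\begin{align*}
 \cost(P)-1&\ge\Pr[\mathcal F]\big(H(L_X\mid u,\mathcal F)-H(u\mid L_X,\mathcal F)\big)\\
 &=\Pr[\mathcal F]\big(H(L_X\mid\mathcal F)-H(u\mid\mathcal F)\big)\ge0 .
\end{align*}
So $\cost(P)\ge1\ge\kappa(\lambda)$.

Otherwise an odd class $Q$ accounts for more than half. Merge the colors of all other classes
into one color $\circ$. The expression for the cost does not increase. Write
\[
 x_u=P(u,Q,Q),\qquad x'_u=P(u,Q,*),\qquad y_u=P(u,\circ,\circ),\qquad y'_u=P(u,\circ,*).
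\]
Then $x:=x_0+x_1\ge y:=y_0+y_1$. For a parameter $\beta\in[0,1]$ we perform three steps. Replace
each of $X,Y$ that lies in $Q$ by a new color $\bullet$, independently with probability $\beta$.
Merge $\bullet$ with $\circ$. Merge the result with $*$.

The new distribution is admissible and has the single class $Q$. The contributions to its rate
from pairs in $Q\times Q$ and in $Q\times\{*\}$ are multiplied by $1-\beta^2$ and $1-\beta$, so the
rate does not grow. The subtracted sum in the cost drops by at most
$(2\beta-\beta^2)h(x_0,x_1)+h(y_0,y_1)$. The first and third steps do not increase
$I(X;Y\mid u)=2H(X\mid u)-H(X,Y\mid u)$. The second step lowers it by
\begin{multline*}
 \sum_u\Big(2h\big(\beta(x_u+x'_u),y_u+y'_u\big)-2h(\beta x'_u,y'_u)-h(\beta^2x_u,y_u)\Big)\\
 \ge\sum_u\Big(2h(\beta x_u,y_u)-h(\beta^2x_u,y_u)\Big).
\end{multline*}
Altogether the cost drops by at least $2\psi(\beta)-\psi(\beta^2)$, where
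\[
 \psi(\beta)=\sum_uh(\beta x_u,y_u)-\beta h(x_0,x_1)-h(y_0,y_1)
 =h(\beta x,y)-h(\beta x_0+y_0,\beta x_1+y_1).
\]
The last equality computes the entropy of a $2\times2$ table by rows and by columns. It shows
that $\psi(y/x)\ge0$, since $h(y,y)=2y$. Let $\beta$ maximize $\psi$ on $[0,1]$. Then
$2\psi(\beta)\ge\psi(\beta)\ge\psi(\beta^2)$, and we are back in the first case.
\end{proof}

\subsection{Contribution of bad configurations}

\begin{lemma}\label{lem:bad}
Draw a configuration with $k$ cut edges, with probability proportional to $f(U)g(M)$. The
probability that it is bad, balanced and has $\iota<c''K$ is $o(1)$.
\end{lemma}
\begin{proof}
Choose small constants $\eta,\gamma,1/R,\zeta$ in this order, with $(4\gamma)^\eta\le1/16$ and
$(1+4/\gamma)/\sqrt R\le\eta$. Call a class \emph{large} if it has at least $\gamma K$ nodes. There
are at most $4/\gamma$ large classes. Below, ``typically'' means with probability $1-o(1)$.

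\emph{Sampling.} Given $U$ and $M$, the set $B$ is a uniform $K$-subset of the $2K-k$ uncut edges.
Let $Q$ be a large odd class, and let $\tau$ be the sum of $\min\{\lambda_e,\sqrt K\}$ over the uncut
edges that meet $Q$. The part of this sum in $B$ has mean $(\frac12+o(1))\tau$ and variance at most
$\tau\sqrt K$. If $\Lambda_Q(B)\ge\lambda_1$ and $\Lambda_Q(D)<\lambda_0$, then $\tau\ge\lambda_1K$
and this part is at least $\tau\lambda_1/(\lambda_0+\lambda_1)$. By Chebyshev's inequality, this has
probability $O(K^{-1/2})$. So we may restrict attention to balanced configurations with
\begin{equation}\label{eq:lowrate}
 \Lambda_Q(B)<\lambda_1\quad\text{for all large odd classes }Q .
\end{equation}

\emph{Colors.} A node $v$ of a large odd class $Q$ with $1/R\le r_v\le R$ gets the color
$(Q,\tilde r_v)$, where $\tilde r_v$ is $r_v$ rounded to a power of $1+\zeta$. A node of a large
mobile bipartite class is colored by its class and side. All other nodes get the color $*$. The
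number of colors does not depend on $K$. The coloring depends on $U$ only through mobility, so
flips do not change it. Let $\hat P$ be the distribution of the state $u$ and the two colors $X,Y$
of a uniformly random, randomly oriented edge of $B$.

\emph{The matching.} Condition on $U$ and $D$. Then $B$ has density $2^{\iota_2}$ relative to the
uniform distribution on the uncut matchings of $V(B)$. Generate a uniform one by permuting the
nodes inside $U$ and outside $U$ at random and pairing consecutive nodes. By the method of
types, each of the $K^{O(1)}$ values of $\hat P$ then has probability at most
$K^{O(1)}2^{-K\,I_{\hat P}(X;Y|u)}$. Hence typically $\iota_2\ge K\,I_{\hat P}(X;Y\mid u)-\sqrt K$.

Next, if $U$ is balanced, the uniform matching has more than $\eta K$ edges of $\Gamma$ in classes
that are not large with probability at most $2^K(4\gamma)^{\eta K}\le2^{-3K}$. Indeed, fix the
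positions of $\lceil\eta K\rceil$ such edges and expose them first. Each time, at most $\gamma K$
out of at least $K/4$ partners qualify. So typically either $\iota_2>2K$, or $B$ has at most
$\eta K$ such edges.

\emph{The cut.} Condition instead on $M$, $B$ and $U\setminus V(B)$. The states in $B$ are then
independent. An edge $e\in\Gamma$ has state $1$ with probability $t_e/(1+t_e)$, and the other states
are determined. Let $H_e$ be the entropy of the state of $e$. By Chebyshev's inequality,
typically $\iota_1\ge K-\sum_{e\in B}H_e-K^{2/3}$, and $\hat P$ is within $o(1)$ of its conditional
mean $\bar P$. If $\iota_2>2K$, this already gives $\iota\ge c''K$. Otherwise we have
\begin{equation}\label{eq:iota}
 \iota/K\ge1+I_{\bar P}(X;Y\mid u)-\frac1K\sum_{e\in B}H_e-o(1).
\end{equation}

\emph{Edges with a starred end.} We claim that these contribute at most $(2\eta+o(1))K$ to
$\sum_eH_e$. Only edges of $\Gamma$ matter. At most $\eta K$ of them lie in classes that are not
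large, and at most $4/\gamma$ lie in large immobile classes. The others lie in a large odd class and
have an end $v$ with $r_v\notin[1/R,R]$. For $e=vw$ with $r_v<1/R$,
\[
 H_e\le\frac{2\sqrt{r_vr_w}}{1+r_vr_w}\le\frac1{\sqrt R}\cdot\frac{1+r_w}{1+r_vr_w}
 \le\frac{1+\lambda_e}{\sqrt R}.
\]
The case $r_v>R$ is symmetric. Since $H_e\le1$, we may replace $\lambda_e$ by
$\min\{\lambda_e,\sqrt K\}$ here. By \eqref{eq:lowrate}, these edges contribute at most $\eta K$. This
proves the claim. By concavity, the unstarred edges contribute at most
$K\sum_{x,y\ne*}h(\bar P(0,x,y),\bar P(1,x,y))$.

\emph{An admissible distribution.} By Lemma~\ref{lem:classes}(b), an edge of $B$ with no starred
end lies in $\Gamma$. So its ends are in one class, on opposite sides if the class is bipartite. We
change $\bar P$ in three ways. For unstarred edges $vw$ in an odd class, use $\tilde r_v\tilde r_w$
in place of $t_{vw}=r_vr_w$. Recolor as $(*,*)$ the edges that meet a large odd class and have
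$\lambda_e>\sqrt K$; by \eqref{eq:lowrate} there are $O(\sqrt K)$ of them. Finally, mix in an $o(1)$
mass of $(*,*)$ to make $u$ exactly uniform, which is possible by balance.

The result $P$ is admissible, with the numbers $\tilde r_v$. It differs from $\bar P$ by
$O(\zeta)+o(1)$ in total variation. For fixed $\gamma$ and $R$ there are $O(1/\zeta)$ colors, so the
entropy terms change by at most $\eta$ if $\zeta$ is small.

Consider an edge $e=vw$ whose end $v$ has a color from an odd class $Q$. The mean of
$r_v^{1-2u}$ over the state $u$ of $e$ is exactly $\lambda_e$, whether or not $w\in Q$. So $e$
contributes at most $(1+O(\zeta))\lambda_e/K$ to the rate of $Q$, whether or not $w$ is starred. By
\eqref{eq:lowrate}, all rates of $P$ are at most $\lambda_2$. Now \eqref{eq:iota} and
Lemma~\ref{lem:oneclass} give $\iota/K\ge\kappa(\lambda_2)-3\eta-o(1)>c''$, for $\eta$ small enough.
\end{proof}

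By \eqref{eq:good}, the good configurations contribute a non-negative amount to
$\sum_k(w_k-\frac12)\Phi_k$. The bad ones contribute only if $\iota<c''K$, and their total weight
is bounded by Lemma~\ref{lem:bad}. This proves Lemma~\ref{lem:positive}.

\section{An optimal approximate factorization}

We now prove Theorem~\ref{thm:robust}(b). The first step compresses \eqref{eq:coloring}. It is a
form of random binning~\cite{SW}, close to the way Kerenidis, Laplante, Lerays, Roland and
Xiao~\cite{KLLRX} compress protocols to their internal information.

\begin{lemma}\label{lem:compress}
Suppose that a scheme has rate $\lambda\in(0,1)$ and cost less than $c$. For large $n$ there is a
matrix of non-negative rank at most $2^{cN}$ whose entries are $\lambda^{k(U,M)}\pm2^{-\Omega(n)}$.
\end{lemma}
\begin{proof}
We treat the rows of each size $|U|=\pi n$ separately, at the price of a factor $n$. Give $u$ the
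distribution $\Pr[u=1]=\pi$. The cost is concave in $\pi$, and exchanging $a_0$ with $a_1$ replaces
$\pi$ by $1-\pi$. So we may assume that the cost has not increased. Let $4\xi$ be the difference
between $c$ and the original cost. We use a constant $\zeta\ll\xi$, and write $o_\zeta$ for
quantities that tend to $0$ with $\zeta$, uniformly in $\pi$.

Let $f'_x(U)=f_x(U)$ if the empirical distribution of $(\one[v\in U],x_v)$ is within $\zeta$ of the
distribution of $(u,X)$, and let $f'_x(U)=0$ otherwise. Define $g'_x(M)$ likewise, comparing the
color pairs on the edges of $M$, taken in both orders, with $(X,Y)$. Then
\[
 \sum_xf'_x(U)g'_x(M)=\lambda^k\pm2^{-\Omega(n)} .
\]
For $k\le\zeta N/10$ this is Hoeffding's inequality, since the edges are colored independently
under the distribution $f_xg_x/\lambda^k$. For larger $k$, both sides are exponentially small.

Put $\alpha=-2\E\log a_u(X)$ and $\beta=-\E\log p_{XY}$, so that $\alpha+\beta=H(X,Y\mid u)$. We have
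$f'_x\le2^{(-\alpha+o_\zeta)N}$ and $g'_x\le2^{(-\beta+o_\zeta)N}$. At most
$2^{(2H(X|u)+o_\zeta)N}$ colorings have $f'_x(U)>0$, and at most $2^{(H(X,Y)+o_\zeta)N}$ have
$g'_x(M)>0$. Select each coloring independently with probability
\[
 q=2^{-(2H(X|u)+H(X,Y)-H(X,Y|u)+\xi)N}.
\]
Let $F(U)$ and $G(M)$ be the maxima of $f'_x(U)$ and $g'_x(M)$ over the selected colorings, or $0$ if
there are none. With sums over selected colorings,
\[
 \Big|FG-\sum_xf'_xg'_x\Big|\le\sum_{x\ne y}f'_xg'_y .
\]
The upper bound on $FG$ is clear. For the lower bound use $FG\ge\max_xf'_xg'_x$ and
$\min\{f'_xg'_x,f'_yg'_y\}\le\frac12(f'_xg'_y+f'_yg'_x)$. The right side has expectation at most
$q\cdot2^{-(\xi-o_\zeta)N}$.

So the random rank-one matrix $FG/q$ has mean $\lambda^k\pm2^{-\Omega(n)}$. Its entries are at most
$2^{(\cost+\xi+o_\zeta)N}$, because $\cost=2H(X\mid u)+H(X,Y)-2H(X,Y\mid u)$. Average
$\lceil2^{(c-\xi)N}\rceil$ independent copies. By Bernstein's inequality, a given entry deviates from
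its mean by more than $2^{-\xi N/4}$ with probability $\exp(-2^{\Omega(n)})$. A union bound over the
$2^{O(n\log n)}$ entries finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:robust}(b)]
As $\kappa<1$ by Section~\ref{sec:kappa}, we may assume $c<1$. By Lemma~\ref{lem:cont} there is a
scheme of rate $\lambda<1/2$ and cost less than $c$. Here $\lambda>0$, since otherwise $(X,Y)$
determines $u$ and the cost is at least $1$. Choose $\sigma\in[2\lambda,1)$ close to $1$. We have
\[
 (k-1)\sigma^k+k(1-\sigma^{k-1})=k-1+\Pr[\mathrm{Bin}(k,1-\sigma)\ge2],
\]
and the last probability is at most $(1-\sigma)(k-1)$. We approximate the two terms on the left.

Put $z=\sigma/\lambda-1\ge1$. By the binomial theorem, for $k\ge1$,
\[
 (k-1)\sigma^k=\sum_{j\ge2}\big(jz^{j-1}(1+z)-z^j+(-1)^j\big)\binom kj\lambda^k ,
\]
with non-negative coefficients. Dropping the terms with $j>J$ changes this by at most
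$\sigma^J(k-1)$. The matrix $\binom kj$ has non-negative rank at most $n^{2j}$. Replacing $\lambda^k$
by the matrix from Lemma~\ref{lem:compress} adds an error of $o(1)$.

For the second term, select each edge of $M$ independently with probability $\alpha=(1-\sigma)/2$,
and let $Z$ be the set of nodes of the selected edges. Then
\[
 k(1-\sigma^{k-1})=\frac2{1-\alpha}\sum_e\sum_{Z_0:\,Z_0\cap e=\emptyset}
 \one\big[e\in\delta(U),\ |U\cap Z_0|\text{ odd}\big]\cdot\one[e\in M]\,\Pr[Z=Z_0].
\]
Each summand is a non-negative function of $U$ times one of $M$. Dropping the summands with
$|Z_0|>2\alpha n$ causes an error of $o(1)$ and leaves at most $n^22^{h(2\alpha)n}$ of them.

Both approximations vanish where $k=1$. Elsewhere $S\ge2$, so their sum has relative error at most
$(1-\sigma)+\sigma^J+o(1)$. Choose $\sigma$ close enough to $1$ and then $J$ large.
\end{proof}

\section{Estimating the exponent}\label{sec:kappa}

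\begin{lemma}\label{lem:kappa}
We have $1-\frac12\log\frac75\le\kappa<0.83$. Hence $1.3<(20/7)^{1/4}\le2^{\kappa/2}<4/3$.
\end{lemma}

For the upper bound, take $a_1=(5,1)$, $a_0=(1,5)$ and
$p=\frac1{192}\left(\begin{smallmatrix}7&1\\1&7\end{smallmatrix}\right)$. The rate is $1/2$, and the cost is
\[
 2h\big(\tfrac1{16}\big)-H\big(\tfrac{175}{192},\tfrac5{192},\tfrac5{192},\tfrac7{192}\big)
 +1-\tfrac{10}{192}-\tfrac{182}{192}\,h\big(\tfrac1{26}\big)=0.8293\ldots
\]
The lower bound comes from an inequality in two variables. Put $\eta=\ln\frac75=0.33647\ldots$ and
\[
 \phi(r,s)=1+\min\{1,\tfrac37r\}\,(s-\tfrac12)+\min\{1,\tfrac37s\}\,(r-\tfrac12)>0\qquad(r,s>0).
\]

\begin{lemma}\label{lem:two}
Let $r,s>0$, $t=rs$, $\ell=\frac{r+s}{1+t}$, $\phi=\phi(r,s)$ and $\phi'=\phi(\frac1r,\frac1s)$. Then
\[
 \frac1{1+t}\ln\frac{1+t}{\phi}+\frac t{1+t}\ln\frac{1+t}{t\phi'}\le\eta\,\ell .
\]
\end{lemma}

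\begin{proof}[Proof of the lower bound in Lemma~\ref{lem:kappa}]
By the construction in Lemma~\ref{lem:cont} and a small perturbation, it suffices to consider
schemes of rate $\lambda\le1/2$ with strictly positive $a_0,a_1$. Put $r=a_{1-u}(X)/a_u(X)$ and
$s=a_{1-u}(Y)/a_u(Y)$. Given $u$, both have mean $\lambda$. So $\phi(r,s)$ would have mean at most $1$
if $X$ and $Y$ were independent given $u$. By Gibbs' inequality, $I(X;Y\mid u)\ge\E\log\phi(r,s)$.
Given $X$ and $Y$, the actual value of $u$ has probability $1/(1+t)$, and the other value replaces
$(r,s)$ by $(1/r,1/s)$. Therefore Lemma~\ref{lem:two} yields
\[
 (1-\cost)\ln2=\big(H(u\mid X,Y)-I(X;Y\mid u)\big)\ln2\le\eta\,\E[\ell].
\]
Finally, $\ell$ is the conditional mean of $(r+s)/2$ given $X,Y$. So $\E[\ell]=\lambda\le1/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
By symmetry assume $t\le1$ and $r\le s$. Write $\sigma=r+s$. By Jensen's inequality, the left side is
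at most $\ln J$ with $J=1/\phi+1/\phi'$. Except in the first case we show $J\le1.4^\ell$.

\emph{Case 1: $s\le\frac37$.} Here $\phi=1+\frac67t-\frac3{14}\sigma\ge0.8$ and $\phi'=\sigma/t$. We need
$(1+t)\ln(1+t)-t\ln\sigma-\ln\phi-\eta\sigma\le0$. For fixed $t$ the left side decreases in $\sigma$, so
assume $r=s$. Then $1-\phi=\frac37r(1-2r)\le\frac3{56}$, which gives $-\ln\phi\le0.442\,r(1-2r)$. Also
$(1+t)\ln(1+t)\le t+t^2/2$. After division by $r$, it remains to note that
\[
 0.442+r\big(0.21+\ln\tfrac1{2r}\big)\le0.442+\tfrac12e^{-0.79}<0.67<2\eta .
\]

\emph{Case 2: $r\le\frac37\le s\le\frac73$.} Here $J=14/a+14t/b$ with $a=14-3r-3s+12t$ and
$b=6+11r+7t$. Fix $r$ and view $T=(1+t)J$ as a function of $s$. Then $T''=28(A/b^3-B/a^3)$, where
\[
 A=r^2(6+11r)(11r-1),\qquad B=(12r-3)(3+2r-3r^2).
\]
We claim that $T''\ge-0.01$. For $r\le\frac14$ we have $B\le0$, $A\ge-0.01$ and $b\ge6$. For
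$r\ge\frac14$ we have $A\ge0$, $a\ge12.7$, $a-b\ge1-\frac73r\ge0$ and $B\le40r-10$. In this range $A$ is
convex, with $A(0.36)>3.8$ and $39<A'(0.36)<40$, so $A\ge40r-10.7$. Thus
$T''\ge-28\cdot0.7/12.7^3>-0.01$.

Hence $T$ exceeds its chord by at most $0.001$ on $[\frac37,1]$ and by at most $0.003$ on $[1,\frac73]$.
On these intervals we compare $J$ with the lines $0.956+0.44\ell$ and $0.885+0.51\ell$ respectively.
Both lie below $1.4^\ell$, and both become linear in $s$ when multiplied by $1+t$. So three checks
suffice.
\begin{itemize}
\item At $s=\frac37$ we need $J\le0.955+0.44\ell$. We have $J=\frac{98}{89+15r}+\frac{3r}{3+7r}$. The first
term is at most $1.1012-0.173r$ by convexity. The second is at most $0.042+0.476r$, as
$0.126-1.278r+3.332r^2$ has no real root. By concavity, $\ell=\frac{3+7r}{7+3r}\ge0.4285+0.689r$.
\item At $s=1$ we have $\ell=1$ and need $J\le1.392$. Here $J=\frac{14}{11+9r}+\frac{7r}{3+9r}$. Clearing
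denominators gives $3.936-27.608r+49.752r^2\ge0$, and this quadratic has no real root.
\item At $s=\frac73$ we need $J\le0.882+0.51\ell$. Here $J=\frac{14}{7+25r}+\frac{49r}{9+41r}$ and
$\ell=\frac{7+3r}{3+7r}$. Clearing denominators gives $13.608+34.944r+221.848r^2-678.4r^3\ge0$. This
holds since $678.4r^3\le221.848r^2+30r$ for $r\le\frac37$.
\end{itemize}

\emph{Case 3: $\frac37\le r\le s\le\frac73$.} Here $\phi=1+\frac67t-\frac3{14}\sigma$ and
$t\phi'=t+\frac67-\frac3{14}\sigma$. For fixed $t$, the function $\ln J-\eta\ell$ is convex in $\sigma$. One
end of the range is $r=\frac37$, which is covered by Case~2. At the other end $r=s$. There
$y=1-\ell\in[0,0.28]$ and
\[
 J=1+\frac{36\ell+4\ell^2}{168-78\ell+10\ell^2}\le1+\frac{40(1-y)}{100+58y}\le1.4-0.54y
 \le1.4(1-\eta y)\le1.4^\ell .
\]

\emph{Case 4: $s\ge\frac73$.} Here $r\le\frac37$ and $J=\frac{14}{7+11r+6t}+\frac{14t}{6+11r+7t}$. Fix $t$ and
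let $r=t/s$. Then
\[
 (1+t)\frac{d\ln J}{ds}\le\frac1s\cdot\frac{11r(1+t)}{6(1+t)+11r}\le\frac37\cdot\frac{66}{117}<0.25,
 \qquad(1+t)\,\eta\,\frac{d\ell}{ds}=\eta\Big(1-\frac rs\Big)\ge\frac{40}{49}\eta>0.27 .
\]
So $\ln J-\eta\ell$ decreases in $s$, and $s=\frac73$ is covered by Case~2.
\end{proof}

\subsection{What remains open}

The base for exact formulations lies between $2^{\kappa/2}$ and $\sqrt2$. The factorization in
Theorem~\ref{thm:robust}(b) does not yield an extended formulation, and exact and approximate
non-negative rank can be far apart~\cite{CLRS}. We do not know whether they have different
exponents here. We also know no closed form for $\kappa$; Lemma~\ref{lem:kappa} places it between
$0.757$ and $0.83$.

\end{document}
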